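# From global entropy bounds to sharp local chaos

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two universal inequalities for an exchangeable law of $n$ particles. If its relative entropy with respect to some product measure is bounded, then any $k$ particles are within $O(k/n)$ of independent in total variation. If the positive part of the log-likelihood ratio has a bounded second moment, they are within $O(k^2/n^2)$ of independent in relative entropy. The rates and the moment condition are optimal. As applications, we obtain sharp local chaos for mean field Gibbs measures with singular or discrete interactions at every nondegenerate temperature, including phase coexistence. We also prove sharp, uniform-in-time propagation of chaos for the two-dimensional vortex model at every positive viscosity.

## 1. Introduction and results

Let $E$ be a standard Borel space, $P$ an exchangeable probability measure on $E^n$ with $n\ge2$, and $P_k$ its marginal on $E^k$. We write $H$ for relative entropy, $\|\cdot\|$ for the total variation ($L^1$) norm, and $\langle\phi,\nu\rangle=\int\phi\,d\nu$.

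### 1.1 Previous results

The *global* estimate $H(P|\mu^{\otimes n})=O(1)$ is known for many mean field models [2, 7, 8, 9]. By subadditivity it gives the *local* estimate $H(P_k|\mu^{\otimes k})=O(k/n)$, hence the rate $\sqrt{k/n}$ in total variation.

Lacker [12, 13] discovered that the true entropy rate is $k^2/n^2$. He proved this for regular Gibbs measures at high temperature and for regular diffusions, using a hierarchy of inequalities between consecutive marginals. The closest subsequent results are the following.

- **Gibbs measures.** Ren and S. Wang [16] replaced high temperature by a nonlinear log-Sobolev inequality, for nonsingular forces and a unique equilibrium. Zhang [20] treated Rényi divergences for diffusions at stationarity. Jalowy, Löwe and Terveer [11] found exact asymptotics for the Curie–Weiss model with $\beta\le1$.
- **Dynamics.** Lacker and Le Flem [14] obtained uniformity in time for weak regular interactions. S. Wang [18] treated $W^{-1,\infty}$ kernels, including the vortex model, under a smallness condition equivalent to high viscosity. He left open whether this condition can be removed.

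These proofs all use the structure of the model. Arnese and Lacker [1] write that "it remains unclear how to transfer quantitative global bounds into local bounds in a sharp way". Our main theorem provides this transfer.

### 1.2 The main theorem

Define
$$\mathcal L(P|Q)=1+\int\Big(\log_+\frac{dP}{dQ}\Big)^2dP,$$
with value $\infty$ unless $P\ll Q$. This quantity is bounded whenever $dP/dQ$ is bounded in $L^p(Q)$ for some $p>1$.

**Theorem A.** *There is a universal constant $C$ such that, for every exchangeable $P$ on $E^n$, every probability measure $\mu$ on $E$, and all $1\le k\le n$,*
$$H(P_k\,|\,P_1^{\otimes k})\le C\,\frac{k^2}{n^2}\,\mathcal L(P|\mu^{\otimes n}),\tag{A1}$$
$$\|P_k-P_1^{\otimes k}\|\le C\,\frac kn\,\big(1+H(P|\mu^{\otimes n})\big).\tag{A2}$$

By (A2), every global $O(1)$ entropy bound implies approximate independence at rate $k/n$. This includes systems without noise, such as the Vlasov systems of [8]. Moreover,
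$$H(P_k|\mu^{\otimes k})=H(P_k|P_1^{\otimes k})+kH(P_1|\mu),\tag{1}$$
so (A1) reduces sharp local chaos to a global estimate and a one-particle estimate.

**Optimality.** The Gaussian example of [12] shows that the rates cannot be improved. One cannot replace $P_1$ by $\mu$, as is seen from $P=\nu^{\otimes n}$ with $H(\nu|\mu)=1/n$.

The exponent 2 in $\mathcal L$ is also optimal. Let $\mu$ be uniform on $\{\pm1\}$, let $1\le q<2$ and $\varepsilon=n^{-q}$, and put
$$P=(1-\varepsilon)\mu^{\otimes n}+\tfrac\varepsilon2\big(\delta_{1}^{\otimes n}+\delta_{-1}^{\otimes n}\big).$$
Then $P_1=\mu$, and $\log_+(dP/d\mu^{\otimes n})$ has bounded $q$-th moment under $P$. Yet for $k=\lceil10\log n\rceil$ and large $n$,
$$H(P_k|\mu^{\otimes k})\ge\varepsilon\big(\log(\varepsilon2^{k-1})-1\big)\ge \tfrac13kn^{-q}\gg k^2/n^2 .$$

Theorem A also gives a finite de Finetti theorem. Without further assumptions, the optimal total variation bound on a general state space has order $k^2/n$ [5].

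**Corollary.** *Let $M=\int\mu^{\otimes n}\pi(d\mu)$ be any mixture of product measures. There is a probability measure $\pi'$ such that $M'_k=\int\nu^{\otimes k}\pi'(d\nu)$ satisfies, for all $k\le n$,*
$$H(P_k|M'_k)\le C\frac{k^2}{n^2}\mathcal L(P|M),\qquad\|P_k-M'_k\|\le C\frac kn\big(1+H(P|M)\big).$$

### 1.3 Gibbs measures

Let $\lambda$ be a probability measure on $E$ and let $\beta>0$. Let $V:E^2\to(-\infty,\infty]$ be symmetric and measurable, with
$$\inf V>-\infty,\qquad\sup_x\int V(x,y)^2\lambda(dy)<\infty.\tag{G}$$
The Gibbs measure, normalized as in [12], and its free energy are
$$P\propto\exp\Big(-\frac\beta{n-1}\sum_{i<j}V(x_i,x_j)\Big)\lambda^{\otimes n},\qquad\mathcal F(\nu)=H(\nu|\lambda)+\frac\beta2\langle V,\nu^{\otimes2}\rangle .$$
For a minimizer $\mu$ of $\mathcal F$, put $V\mu(x)=\int V(x,y)\mu(dy)$ and
$$W_\mu(x,y)=\beta\big(V(x,y)-V\mu(x)-V\mu(y)+\langle V,\mu^{\otimes2}\rangle\big).$$
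Call $\mu$ *nondegenerate* if $-1$ is not an eigenvalue of the integral operator $W_\mu$ on $L^2(\mu)$.

**Theorem B.** *Assume (G). The constants below do not depend on $k$ or $n$.*

*(i) Suppose $\mathcal F$ has finitely many minimizers $\mu_1,\dots,\mu_r$, all nondegenerate. There are probability weights $\pi^n_a$, converging to positive limits, such that*
$$H\Big(P_k\,\Big|\,\sum_{a=1}^r\pi_a^n\,\mu_a^{\otimes k}\Big)\le C\frac{k^2}{n^2}\qquad(1\le k\le n).$$

*(ii) If moreover $r=1$ and $W_{\mu_1}\ne0$, then $H(P_k|\mu_1^{\otimes k})\ge ck^2/n^2$ for some $c>0$, all large $n$ and all $2\le k\le n$.*

*(iii) Conversely, if a minimizer $\mu$ satisfies $H(P_k|\mu^{\otimes k})\le Ck^2/n^2$ for all $k\le n$, then it is the only minimizer and it is nondegenerate.*

This covers singular interactions, discrete models and phase transitions, the three cases explicitly excluded in [12]. Here are some examples.

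- Any bounded $V$ satisfies (G). For the Curie–Weiss model, (i) applies at every $\beta\ne1$.
- Let $V=|x-y|^{-s}$ on $\mathbb R^d$, with $0<s<d/2$ and $\lambda$ of bounded density. This includes the three-dimensional Coulomb gas.
- Let $V=-\log|x-y|$, with $d\lambda/dx\le C(1+|x|)^{-d-\beta-1}$. The same $P$ arises from the kernel $\log\frac{(1+|x|)(1+|y|)}{|x-y|}$ and reference measure proportional to $(1+|x|)^\beta\lambda$, and these satisfy (G).

In the last two examples $W_\mu\ge0$. By (8) below, there is then a unique, nondegenerate minimizer at every temperature.

For these repulsive gases, uniform partition function bounds are due to [4, 19]. The authors of [4] also announce a companion paper with two-sided local estimates, so I claim no priority for that special case. Theorem B does not cover the quadratically growing potentials of [12, 16], and it does not estimate Fisher information.

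### 1.4 Singular dynamics

On $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, consider the class of kernels used in [9, 18]:
$$K=\operatorname{div}A+J,\qquad A,J\in L^\infty,\qquad\operatorname{div}\operatorname{div}A=0,$$
where $A$ is a matrix field and $(\operatorname{div}A)_\alpha=\sum_\gamma\partial_\gamma A_{\alpha\gamma}$. The Biot–Savart kernel on $\mathbb T^2$ has this form with $J=0$ [7, 9]. Let $P(t)$ be the law at time $t$ of
$$dX^i=\frac1{n-1}\sum_{j\ne i}K(X^i-X^j)\,dt+\sqrt{2\sigma}\,dB^i,\qquad P(0)=\rho_0^{\otimes n}.$$
For singular $K$, this means any weak limit of the laws obtained by mollifying $K$. For the Biot–Savart kernel it is the law of the actual solution. The mean field equation is
$$\partial_t\rho+\operatorname{div}(\rho\,K*\rho)=\sigma\Delta\rho .$$

**Theorem C.** *(i) Let $\sigma>0$, and let $\rho$ be a smooth probability density solving this equation on $[0,T)$, where $T\le\infty$. Put $a(t)=\|\rho_t-1\|_{C^2}+\|J\|_\infty$. If $1/\rho$ and $a$ are bounded and $\int_0^Ta\,dt<\infty$, then*
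$$\sup_{t<T}H\big(P_k(t)\,|\,\rho_t^{\otimes k}\big)\le C\frac{k^2}{n^2}\qquad(1\le k\le n).$$

*(ii) For the Biot–Savart kernel, every $\sigma>0$ and every smooth $\rho_0>0$, this holds with $T=\infty$.*

*(iii) For the Biot–Savart kernel, $\sigma=0$, smooth $\rho_0>0$ and $T<\infty$, we have $\sup_{t\le T}H(P_k(t)|P_1(t)^{\otimes k})\le C_Tk^2/n^2$.*

No smallness of $K$ is required. For independent initial data, this answers the question left open in [18].

### 1.5 Method and credit

The new ingredient is a weighted subadditivity inequality for a *dependent* reference measure (Lemma 2). Its weights telescope along the martingale of marginal densities (Lemma 3).

Several supporting ideas are known. Lemma 1 uses the standard symmetrization of self-normalized sums [15]. Second differences of the marginal entropies were used in [16, 18]. Step 2 of Section 3 is a correlation rounding argument, as in [10]. Step 1 of Section 4 adapts the computation of Jabin and Z. Wang [9]. Under the much stronger hypothesis that $dP/d\mu^{\otimes n}$ is bounded in $L^2$, correlation bounds follow from orthogonality of the Hoeffding decomposition; see for example [6].

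## 2. Proof of Theorem A

Constants in this section are universal. Write $F=dP/d\mu^{\otimes n}$ and $f_m=dP_m/d\mu^{\otimes m}$, with $f_0=1$. We always take symmetric versions of such densities. We use Pinsker's inequality, and subadditivity in the form $nH(P_1|\mu)\le H(P|\mu^{\otimes n})$.

Let $h(t)=t\log t-t+1$ and $\Psi(s)=|s|\log(1+|s|)$. Then
$$h(1+s)\asymp\Psi(s)\ \ (s\ge-1),\qquad\Psi(s)\le s^2,\qquad\Psi(s+t)\le4\Psi(s)+4\Psi(t).\tag{2}$$

For $X\sim P$, let $\nu_j$ and $\gamma_j$ be the conditional laws of $X_{j+1}$ and of $(X_{j+1},X_{j+2})$ given $X_1,\dots,X_j$. Put $e_j=\mathbb EH(\nu_j|\mu)$ and $I_j=\mathbb EH(\gamma_j|\nu_j^{\otimes2})$. The chain rule and exchangeability give
$$H(P_k|\mu^{\otimes k})=\sum_{j=0}^{k-1}e_j,\qquad e_{j+1}=e_j+I_j.\tag{3}$$

### 2.1 Weighted subadditivity

**Lemma 1.** *Let $\phi\in L^2(\mu)$ have mean zero and variance $s^2$. On $E^m$ put $S=\sum_i\phi(y_i)$ and $R=\sum_i\phi(y_i)^2+ms^2$. For any measurable $G\ge0$, with $w=1+\log_+G$,*
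$$\int\frac{GS^2}{w}\le4\int GR+2ms^2,\qquad\int GS^2\le4\int wGR+2ms^2,$$
*where the integrals are against $\mu^{\otimes m}$.*

*Proof.* Assume $s>0$. Let $y,y'$ be independent with law $\mu^{\otimes m}$. Put $d_i=\phi(y_i)-\phi(y_i')$, $\tilde S=\sum d_i$ and $\tilde R=\sum d_i^2$. Given the $|d_i|$, the sum $\tilde S$ is a Rademacher sum, so
$$\mathbb E\big[\tilde Re^{\tilde S^2/(4\tilde R)}\big]\le\sqrt2\,\mathbb E\tilde R=2\sqrt2\,ms^2,$$
where the integrand is zero if $\tilde R=0$.

The function $(x,r)\mapsto re^{x^2/(4r)}$ is jointly convex, being a positive combination of the convex functions $x^{2j}r^{1-j}$. Since $\mathbb E[(\tilde S,\tilde R)|y]=(S,R)$, Jensen's inequality gives $\int Re^{S^2/(4R)}\le2\sqrt2\,ms^2$.

Young's inequality $Gz\le G(1+\log G)+e^{z-2}$, with $z=S^2/(4R)$, gives
$$GS^2\le4wGR+4e^{-2}Re^{S^2/(4R)}.$$
Both claims follow, because $w\ge1$ and $8\sqrt2e^{-2}<2$. ∎

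**Lemma 2.** *Let $Q=G\mu^{\otimes m}$ and $Q'=rQ$ be exchangeable probability measures, with $Q_1=\mu$. Then*
$$mH(Q_1'|\mu)\le C\,\mathbb E_Q\big[(1+\log_+G)\,h(r)\big].$$

*Proof.* Let $w=1+\log_+G$ and $Y\sim Q$. Split $r-1=u+v$, where $u=\min(r-1,1)$ and $v=(r-2)_+$. Then
$$u^2+v+v\log(1+v)\le Ch(r).\tag{4}$$
Put $b=\mathbb E_Qv=-\mathbb E_Qu\in[0,1]$. Define centered functions on $E$ by
$$\bar u=\mathbb E_Q[u|Y_1=\cdot\,]+b,\qquad\bar v=\mathbb E_Q[v|Y_1=\cdot\,]-b.$$
Then $dQ_1'/d\mu=1+\bar u+\bar v$.

Apply Lemma 1 with $\phi=\bar u$. Since $Q_1=\mu$, it gives $\mathbb E_Q[S^2/w]\le10ms^2$. By symmetry of $u$,
$$ms^2=\mathbb E_Q[uS]\le\big(\mathbb E_Q[wu^2]\big)^{1/2}(10ms^2)^{1/2}.$$
Hence $m\int\bar u^2d\mu\le10\,\mathbb E_Q[wu^2]$.

Next, $(1-b+vG)\mu^{\otimes m}$ is an exchangeable probability measure with first marginal $(1+\bar v)\mu$. By ordinary subadditivity and (2),
$$m\int h(1+\bar v)\,d\mu\le\int h(1-b+vG)\,d\mu^{\otimes m}\le C\big(b^2+\mathbb E_Q[v\log(1+vG)]\big).$$
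Here $b^2\le\mathbb E_Qv$ and $\log(1+vG)\le\log(1+v)+\log_+G$.

Finally, $h(1+\bar u+\bar v)\le C(\bar u^2+h(1+\bar v))$ by (2). Combine the two estimates and use (4). ∎

### 2.2 Two particles

Define $\Phi\ge0$ by
$$\Phi(1)=\Phi'(1)=0,\qquad\Phi''(t)=\frac{2+\log_+t}{t}.$$
Then $\Phi(t)\le2h(t)+\frac12t\log_+^2t$, and $\Phi(t)\sim\frac12t\log^2t$ as $t\to\infty$. Consequently
$$1+\int\Phi(F)\,d\mu^{\otimes n}\asymp\mathcal L(P|\mu^{\otimes n}).\tag{5}$$

**Lemma 3.** *If $P_1=\mu$, then $H(P_2|\mu^{\otimes2})\le Cn^{-2}\mathcal L(P|\mu^{\otimes n})$.*

*Proof.* Assume the right side is finite, and fix $1\le m<n$. Since $f_1=1$, for almost every $x$ the measure $Q'=f_{m+1}(\cdot,x)\mu^{\otimes m}$ is a probability measure with first marginal $f_2(\cdot,x)\mu$. Apply Lemma 2 with $Q=P_m$ and integrate in $x$:
$$mH(P_2|\mu^{\otimes2})\le C\int(1+\log_+f_m)\,f_m\,h(f_{m+1}/f_m)\,d\mu^{\otimes(m+1)}.\tag{6}$$

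For $t>0$ and $r\ge0$, we claim that
$$\Phi(tr)-\Phi(t)-\Phi'(t)(tr-t)=t\int_1^r\frac{r-s}s\big(2+\log_+(ts)\big)ds\ \ge\ t(1+\log_+t)h(r).$$
The equality is Taylor's formula. Since $h(r)=\int_1^r\frac{r-s}sds$, the inequality is clear for $r\ge1$. For $r<1$, use $\log_+(ts)\ge\log_+t+\log s$ for $s\le1$, together with
$$\int_0^1(1-r/s)_+(1+\log s)\,ds\ge0.$$
The latter is Chebyshev's integral inequality: both factors are nondecreasing, and the second has integral zero.

Apply the claim with $t=f_m$ and $tr=f_{m+1}$. The linear term vanishes on integrating in $x_{m+1}$. So the integral in (6) is at most $\int\Phi(f_{m+1})-\int\Phi(f_m)$. Summing over $m$ gives
$$\binom n2H(P_2|\mu^{\otimes2})\le C\int\Phi(F)\,d\mu^{\otimes n},$$
and (5) finishes the proof. ∎

The next lemma removes the assumption $P_1=\mu$.

**Lemma 4.** $\mathcal L(P|P_1^{\otimes n})\le C\mathcal L(P|\mu^{\otimes n})$.

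*Proof.* Let $\alpha=\mathcal L(P|\mu^{\otimes n})^{1/2}<\infty$ and $f=f_1$. Subadditivity gives $n\int h(f)d\mu\le\alpha$. We have $\log(dP/dP_1^{\otimes n})=\log F+Z$ almost surely under $P$, where $Z=-\sum_i\log f(x_i)$. It therefore suffices to show that $\mathbb E_PZ_+^2\le C\alpha^2$.

For $0<\varepsilon\le\frac12$, let $Z_\varepsilon=-\sum_i\log(f(x_i)\vee\varepsilon^2)$. Treating $s\ge\frac14$ and $s<\frac14$ separately, one finds
$$(s\vee\varepsilon^2)^{-1/2}-1+\tfrac12(s-1)\le C_0\,\varepsilon^{-1}h(s)\qquad(s\ge0).$$
Hence $\int e^{Z_\varepsilon/2}d\mu^{\otimes n}\le e^{C_0\alpha/\varepsilon}$. Also $Z\ge Z_\varepsilon$, and
$$\mathbb E_P[Z-Z_\varepsilon]=n\int f\log_+(\varepsilon^2/f)\,d\mu\le n\varepsilon^2\mu(f\le\tfrac14)\le C\alpha\varepsilon^2 .$$

For $t\ge8C_0\alpha$ take $\varepsilon=4C_0\alpha/t$, so that $\mu^{\otimes n}(Z_\varepsilon>t)\le e^{-t/4}$. Splitting according to whether $F>e^{t/8}$, we obtain
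$$P(Z>2t)\le P(Z_\varepsilon>t)+P(Z-Z_\varepsilon>t)\le P(\log F>t/8)+e^{-t/8}+C\alpha^3t^{-3}.$$
Multiply by $t$ and integrate over $t\ge8C_0\alpha$. Smaller values of $t$ contribute $O(\alpha^2)$. ∎

### 2.3 Proof of (A1)

Write $\mathcal L=\mathcal L(P|\mu^{\otimes n})$. If $k>n/2$, then (1) gives $H(P_k|P_1^{\otimes k})\le H(P|\mu^{\otimes n})\le\mathcal L$, which suffices.

Let $j<k\le n/2$. Given $X_1,\dots,X_j$, the remaining coordinates are exchangeable, with density $F/f_j$. Lemmas 3 and 4, applied to this conditional law, give
$$I_j\le\frac C{(n-j)^2}\Big(1+\mathbb E_P\log_+^2\frac F{f_j}\Big)\le\frac{C\mathcal L}{n^2}.$$
The last step uses $f_j\log_+^2(1/f_j)\le1$. By (3) with reference measure $P_1$,
$$H(P_k|P_1^{\otimes k})=\sum_{j=0}^{k-2}(k-1-j)I_j\le C\frac{k^2}{n^2}\mathcal L.\qquad∎$$

### 2.4 Proof of (A2)

Assume $H:=H(P|\mu^{\otimes n})<\infty$. Define
$$\Delta[P]=f_k-1-\sum_{i\le k}(f_1(x_i)-1)\in L^1(\mu^{\otimes k}).$$
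This is affine in $P$, and $\Delta[P]-\Delta[P_1^{\otimes n}]$ is the density of $P_k-P_1^{\otimes k}$.

We first show that product measures satisfy
$$\|\Delta[\nu^{\otimes n}]\|_1\le6kH(\nu|\mu).\tag{7}$$
Let $g=\sqrt{d\nu/d\mu}-1$ and $\eta=\int g^2d\mu$. Then $\eta\le H(\nu|\mu)$ and $\int g\,d\mu=-\eta/2$. Put $g_i=g(x_i)$ and $\Gamma_j=\prod_{i\le j}(1+g_i)$. We have
$$\|\Gamma_j-1\|_2^2=2-2(1-\eta/2)^j\le\min(2,j\eta),$$
$$\Delta[\nu^{\otimes n}]=2\sum_{j\le k}(\Gamma_{j-1}-1)g_j+(\Gamma_k-1)^2-\sum_{j\le k}g_j^2 .$$
Each of the last two terms has $L^1$ norm at most $k\eta$. In the first sum, write $g_j=(g_j+\eta/2)-\eta/2$. The centered parts give orthogonal terms, whose sum has $L^2$ norm at most $k\eta$. The remainder also has $L^2$ norm at most $k\eta$. This proves (7).

Now decompose $P$ according to the size of $F$. For $j\ge1$ let $\Omega_j=\{j-1\le\log_+F<j\}$ and $p_j=P(\Omega_j)$. When $p_j>0$, let $P^{[j]}=P(\cdot\,|\Omega_j)$. This law is exchangeable, with density at most $e^{L_j}$, where $L_j=j+\log(1/p_j)$.

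By (A1) and Pinsker's inequality, $\|P^{[j]}_k-(P^{[j]}_1)^{\otimes k}\|\le CL_jk/n$. Also $H(P_1^{[j]}|\mu)\le L_j/n$. With (7), this gives $\|\Delta[P^{[j]}]\|_1\le CL_jk/n$.

Since $\sum_{j\ge1} e^{-j}\le1$, Gibbs' inequality gives $\sum p_j\log(1/p_j)\le\sum jp_j$. Moreover $\sum jp_j\le1+\mathbb E_P\log_+F\le2+H$. Therefore
$$\|\Delta[P]\|_1\le\sum_jp_j\|\Delta[P^{[j]}]\|_1\le C\frac kn(1+H).$$
Applying (7) to $\nu=P_1$ completes the proof. ∎

*Proof of the Corollary.* Assume $P\ll M$. Let $F=dP/dM$, $c(\mu)=\int F\,d\mu^{\otimes n}$ and $P^\mu=F\mu^{\otimes n}/c(\mu)$. Then $P=\int P^\mu c(\mu)\pi(d\mu)$, and
$$\int\mathcal L(P^\mu|\mu^{\otimes n})\,c\,d\pi\le3\mathcal L(P|M),\qquad\int H(P^\mu|\mu^{\otimes n})\,c\,d\pi\le H(P|M).$$
These bounds follow from $c\log_+^2(1/c)\le1$ and $\int c\log c\,d\pi\ge0$. Let $\pi'$ be the image of $c\,\pi$ under $\mu\mapsto P^\mu_1$. Apply Theorem A to each $P^\mu$ and use convexity. ∎

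## 3. Proof of Theorem B

Constants now depend on $(\lambda,V,\beta)$.

### 3.1 Preliminaries

Minimizers of $\mathcal F$ exist by the direct method in the weak topology of $L^1(\lambda)$. Let $\mu$ be one, and let $\nu\propto e^{-\beta V\mu}\lambda$, which has bounded density. Convexity of entropy gives
$$\mathcal F((1-t)\mu+t\nu)\le\mathcal F(\mu)-tH(\mu|\nu)+O(t^2).$$
So $\mu=\nu$. By (G), $V\mu$ and $\log(d\mu/d\lambda)$ are then bounded.

Thus $W=W_\mu$ satisfies, for some constant $B$ and all $x$,
$$W\ge-B,\qquad\int W(x,y)^2\mu(dy)\le B^2,\qquad\int W(x,y)\mu(dy)=0 .$$
Put $U_n=\frac1{n-1}\sum_{i<j}W(x_i,x_j)$. Direct substitution gives
$$\mathcal F(\nu)-\mathcal F(\mu)=H(\nu|\mu)+\tfrac12\langle W,\nu^{\otimes2}\rangle,\tag{8}$$
$$e^{-\frac\beta{n-1}\sum_{i<j}V(x_i,x_j)}\lambda^{\otimes n}=e^{-n\min\mathcal F}\,e^{-U_n}\mu^{\otimes n}.\tag{9}$$
The operator $W$ is Hilbert–Schmidt, and the second variation of (8) shows that $\mathrm{Id}+W\ge0$. If $\mu$ is nondegenerate, then $\mathrm{Id}+W$ is positive with a bounded inverse.

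We need two more facts. First, for any probability measures $\gamma$ on $E^2$ and $\nu\le D\mu$,
$$\langle W,\gamma\rangle\ge\langle W,\nu^{\otimes2}\rangle-CD\sqrt{H(\gamma|\nu^{\otimes2})}.\tag{10}$$
To see this, let $Z=W+B\ge0$ and $t>0$. The Donsker–Varadhan inequality and $e^{-z}\le1-z+z^2/2$ give
$$-t\langle Z,\gamma\rangle\le H(\gamma|\nu^{\otimes2})-t\langle Z,\nu^{\otimes2}\rangle+\tfrac{t^2}2\langle Z^2,\nu^{\otimes2}\rangle .$$
Optimizing in $t$ yields (10).

Second, we use the classical limit theorem for degenerate $U$-statistics [17, §5.5.2]. Let $\kappa_j$ be the nonzero eigenvalues of $W$, with orthonormal eigenfunctions $\phi_j$. Let $\xi_j$ be independent standard Gaussians. Under $\mu^{\otimes n}$,
$$U_n\Rightarrow U_\infty=\tfrac12\sum_j\kappa_j(\xi_j^2-1).\tag{11}$$
The usual proof, by finite-rank approximation in $L^2$, gives this jointly with $n^{-1/2}\sum_i\phi_1(x_i)\Rightarrow\xi_1$.

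### 3.2 Proof of (i)

Let $\chi_a=d\mu_a^{\otimes n}/d(\sum_b\mu_b^{\otimes n})$, so that $\sum_a\chi_a=1$. Then $P=\sum_a\pi_a^nP^a$, where $\pi_a^n=\int\chi_a\,dP$ and $P^a=\chi_aP/\pi_a^n$. By joint convexity of relative entropy, it suffices to bound $H(P^a_k|\mu_a^{\otimes k})$ for each $a$.

Fix $a$, and write $\mu=\mu_a$, $\chi=\chi_a$ and $\ell_b=\log(d\mu_b/d\mu)$. The functions $\ell_b$ are bounded, and $\ell_a=0$. With $L_n$ the empirical measure and $g(\nu)=\max_b\langle\ell_b,\nu\rangle$, we have
$$\chi=\Big(\sum_be^{n\langle\ell_b,L_n\rangle}\Big)^{-1}\le e^{-ng(L_n)}.$$
Put $\theta_m=\min\big(1,\sum_{b\ne a}\exp\sum_{i\le m}\ell_b(x_i)\big)$. Then
$$\int\theta_m\,d\mu^{\otimes m}\le\sum_{b\ne a}\Big(\int e^{\ell_b/2}d\mu\Big)^m\le Ce^{-cm},\qquad1-\chi\le\theta_n.\tag{12}$$
Changing $x_n$ multiplies $\chi$ by a factor that lies in $[1/C,C]$ and equals $1+O(\theta_{n-1})$. When $r=1$, we simply have $\chi=1$ and $g=\theta_m=0$.

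For $p\in[1,2]$ define the probability measure
$$Q^{(p)}=Z_n(p)^{-1}(\chi e^{-U_n})^p\mu^{\otimes n}.$$
By (9), $P^a=Q^{(1)}$. Let $S_x=\frac1{n-1}\sum_{j<n}W(x,x_j)$. Under $Q^{(p)}$, the conditional density of $X_n$ given the other coordinates is proportional to $x\mapsto\chi(x_1,\dots,x_{n-1},x)^pe^{-pS_x}$.

Since $S_x\ge-B$ and $\int S_x\,\mu(dx)=0$, Jensen's inequality bounds this density by a constant $D\ge1$ independent of $n$ and $p$. By exchangeability and averaging,
$$\nu_m\le D\mu\quad\text{under }Q^{(p)},\text{ for all }m<n.\tag{13}$$

**Step 1: coercivity.** For $b\ne a$ we have $g(\mu_b)\ge H(\mu_b|\mu)>0$. Fix $\eta>0$ smaller than all these values. We claim that for some $\delta\in(0,1)$,
$$H(\nu|\mu)+\tfrac12\langle W,\nu^{\otimes2}\rangle+(g(\nu)-\eta)_+\ge\delta H(\nu|\mu)\qquad\text{whenever }\nu\le D\mu.\tag{14}$$

Suppose not. Then some probability measure $(1+u_j)\mu\le D\mu$, with entropy $H_j\in(0,\log D]$, violates (14) with $\delta=1/j$. Along a subsequence, $u_j\rightharpoonup u$ in $L^2(\mu)$. Entropy is weakly lower semicontinuous, $g$ is weakly continuous, and $W$ is compact. So by (8), $(1+u)\mu$ is a minimizer at which $g\le\eta$. Hence $u=0$, and
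$$(1-1/j)H_j\le-\tfrac12\langle u_j,Wu_j\rangle_{L^2}\to0.$$

Since $h(1+u_j)\ge u_j^2/(2D)$, the functions $v_j=u_j/\sqrt{H_j}$ are bounded in $L^2$, and $u_j\to0$ in $L^2$. Let $v$ be a weak subsequential limit of $v_j$. Then $\langle v,Wv\rangle\le-2$.

For each $\varepsilon>0$, the functions $v_j1_{\{|u_j|\le\varepsilon\}}$ have the same weak limit $v$. Their squared norms are at most $2(1+\varepsilon)$, because $h(1+u)\ge u^2/(2+2\varepsilon)$ for $|u|\le\varepsilon$. So $\|v\|_2^2\le2$. Thus $v\ne0$ and $\langle v,(\mathrm{Id}+W)v\rangle\le0$, contradicting nondegeneracy.

**Step 2: the global bound.** Let $p=1+\delta$, $Q=Q^{(p)}$ and $\mathsf H=H(Q|\mu^{\otimes n})$. Then
$$-\log Z_n(p)=\mathsf H+p\,\mathbb E_Q[U_n-\log\chi]\ge\mathsf H+pn\big(\tfrac12\langle W,Q_2\rangle+\mathbb E_Qg(L_n)\big).$$
Use the notation of (3) for $Q$. By (10) and (13),
$$\langle W,Q_2\rangle=\mathbb E\langle W,\gamma_m\rangle\ge\mathbb E\langle W,\nu_m^{\otimes2}\rangle-C\sqrt{I_m}.$$

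The function $g$ is convex and Lipschitz in total variation, and $\|\mathbb E[L_n|X_1,\dots,X_m]-\nu_m\|\le2m/n$. So there is a constant $\varepsilon\in(0,\frac14]$ such that $\mathbb Eg(L_n)\ge\mathbb E(g(\nu_m)-\eta)_+$ for all $m<N:=\lceil\varepsilon n\rceil$. For these $m$, (14) yields
$$-\log Z_n(p)\ge\mathsf H-(1-\delta^2)\,n\,e_m-Cn\sqrt{I_m}.$$

By (3), the $e_m$ are nondecreasing with sum $\mathsf H$. Since $N\le n/2$,
$$\frac1N\sum_{m<N}e_m\le\frac{\mathsf H}n,\qquad\frac1N\sum_{m<N}I_m\le\frac{e_N}N\le\frac{2\mathsf H}{\varepsilon n^2}.$$
Averaging over $0\le m<N$ therefore gives
$$-\log Z_n(p)\ge\delta^2\mathsf H-C\sqrt{\mathsf H}\ge-C.$$

Thus $\chi e^{-U_n}$ is bounded in $L^p(\mu^{\otimes n})$. By (11), (12) and uniform integrability, $Z_n(1)\to\mathbb Ee^{-U_\infty}\in(0,\infty)$. By (9), the weights $\pi^n_a$ are proportional to these constants, so they converge to positive limits. Moreover, $F=dP^a/d\mu^{\otimes n}$ satisfies $\|F\|_p\le C$. Theorem A now gives
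$$H\big(P_k^a\,|\,(P_1^a)^{\otimes k}\big)\le Ck^2/n^2.\tag{15}$$

**Step 3: one particle.** Expectations and densities now refer to $P^a$. Apply the second inequality of Lemma 1 with $m=n-1$, $G=f_m$ and $\phi=W(x,\cdot)$.

By (13), $f_m\le Df_{m-1}$, where $f_{m-1}$ may omit any one coordinate $y_i$. Since $\|f_{m-1}\|_p\le C$, we obtain $\int wG\le C$ and $\int wG\,\phi(y_i)^2\le CB^2$. Hence
$$\sup_x\mathbb ES_x^2\le C/n .$$

Let $z=\int e^{-S_x}\mu(dx)$. Because $S_x\ge-B$, we have $e^{-S_x}=1-S_x+O(S_x^2)$ and $1\le z\le1+C\int S_x^2\,\mu(dx)$. The conditional density of $X_n$ equals $(1+O(\theta_{n-1}))e^{-S_x}/z$. Therefore
$$\Big|\frac{d\nu_{n-1}}{d\mu}(x)-1+S_x\Big|\le C\Big(S_x^2+\int S_{x'}^2\,\mu(dx')+\theta_{n-1}\Big).$$

Take expectations. The conditional density averages to $f_1(x)$, and $\mathbb ES_x=W(f_1-1)(x)$. Also $\mathbb E\theta_{n-1}\le Ce^{-cn}$, by (12) and Hölder's inequality. We conclude that
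$$\|(\mathrm{Id}+W)(f_1-1)\|_\infty\le C/n.$$
Nondegeneracy gives $H(P_1^a|\mu)\le\|f_1-1\|_2^2\le C/n^2$. Together with (1) and (15), this proves (i). ∎

### 3.3 Proof of (ii)

The eigenfunction $\phi=\phi_1=W\phi_1/\kappa_1$ is bounded and centered. By the joint convergence in (11) and the $L^p$ bound of Step 2,
$$\mathbb E_P\Big(n^{-1/2}\sum_i\phi(X_i)\Big)^2\to\frac{\mathbb E[\xi_1^2e^{-U_\infty}]}{\mathbb Ee^{-U_\infty}}=\frac1{1+\kappa_1}\ne1.$$
Since $\mathbb E_P\phi(X_1)^2\to1$, it follows that $|\mathbb E_P\phi(X_1)\phi(X_2)|\ge c/n$ for large $n$.

Let $\Xi=\frac1k\sum_{i\ne j\le k}\phi(x_i)\phi(x_j)$. Then $|\mathbb E_P\Xi|\ge ck/n$ for $k\ge2$. Under $\mu^{\otimes k}$, the variable $\Xi$ is centered, and Hoeffding's inequality gives it an exponential moment bounded uniformly in $k$. So $\log\int e^{t\Xi}d\mu^{\otimes k}\le Ct^2$ for $|t|\le t_0$, and
$$H(P_k|\mu^{\otimes k})\ge t\,\mathbb E_P\Xi-Ct^2 .$$
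Choose $t=\pm c'k/n$ with $c'$ small. ∎

### 3.4 Proof of (iii)

Let $Z_n=\int e^{-U_n}d\mu^{\otimes n}$. By (10) with $\nu=\mu$, and the hypothesis for $k=2$,
$$\log Z_n=-H(P|\mu^{\otimes n})-\tfrac n2\langle W,P_2\rangle\le C.$$
By (11) and Fatou's lemma, $\mathbb Ee^{-U_\infty}<\infty$. This excludes the eigenvalue $-1$.

Suppose $\mu'\ne\mu$ is another minimizer. By (9), $P=Z_n^{-1}e^{-U_n'}\mu'^{\otimes n}$ with the same $Z_n$, and $U_n'$ is tight under $\mu'^{\otimes n}$. Choose events $\Omega_n$ with $\mu'^{\otimes n}(\Omega_n)\to1$ and $\mu^{\otimes n}(\Omega_n)\to0$. Then $\liminf P(\Omega_n)>0$, so $H(P|\mu^{\otimes n})\to\infty$. This contradicts the hypothesis for $k=n$. ∎

## 4. Proof of Theorem C

We use the following estimate of Jabin and Z. Wang [9], which also follows from (A2).

**Lemma 5.** *Suppose $|\psi|\le1$ and $\psi(x,y)$ has $\mu$-mean zero in each variable. Then $\Lambda=\frac1{n-1}\sum_{i\ne j}\psi(x_i,x_j)$ satisfies $\int e^{c|\Lambda|}d\mu^{\otimes n}\le2e$, with $c>0$ universal.*

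*Proof.* For exchangeable $Q$, (A2), Pinsker's inequality and subadditivity give
$$|\mathbb E_Q\Lambda|\le n\|Q_2-Q_1^{\otimes2}\|+n\|Q_1-\mu\|^2\le C\big(1+H(Q|\mu^{\otimes n})\big).$$
Taking $Q\propto e^{\pm\Lambda/C}\mu^{\otimes n}$ yields $\log\int e^{\pm\Lambda/C}d\mu^{\otimes n}\le1$. ∎

Fix $n$. Let $\tilde A,\tilde J,\tilde K$ be mollifications at a scale so small that $e=(\tilde K-K)*\rho$ satisfies $\|e\|_\infty\le Ca(t)/n$ for all $t$. This is possible because $\tilde A\to A$ and $\tilde J\to J$ in $L^1$. We prove the estimates for the particle system with kernel $\tilde K$, uniformly in the scale. They pass to the limit by joint lower semicontinuity of relative entropy.

The density $F=P(t)/\rho_t^{\otimes n}$ is now smooth and positive. Suppose positive densities $q,\bar q$ solve Fokker–Planck equations with diffusion $\sigma\Delta$ and drifts $b,\bar b$. For $f=q/\bar q$ and $\varphi\in C^2$, integration by parts gives
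$$\frac d{dt}\int\varphi(f)\bar q=-\sigma\int\varphi''(f)|\nabla f|^2\bar q+\int f\varphi''(f)\,\nabla f\cdot(b-\bar b)\,\bar q.\tag{16}$$

### Step 1: the global bound

For a kernel $M$, write $M_i=\frac1{n-1}\sum_{j\ne i}\big(M(x_i-x_j)-M*\rho(x_i)\big)$. Put
$$\Theta(t)=\int_0^t(2+\log_+s)\,ds,\qquad\mathcal D=\int(2+\log_+F)\frac{|\nabla F|^2}F\rho^{\otimes n}.$$
By (16) with $\varphi=\Phi$,
$$\frac d{dt}\int\Phi(F)\rho^{\otimes n}=-\sigma\mathcal D+\sum_i\int\nabla_i\Theta(F)\cdot\big(\operatorname{div}_i\tilde A_i+\tilde J_i+e(x_i)\big)\rho^{\otimes n}.\tag{17}$$
The field $\operatorname{div}_i\tilde A_i$ is divergence free in $x_i$. Integrating its term by parts twice turns the sum in (17) into
$$\sum_i\int\nabla_i\Theta(F)\cdot v_i\,\rho^{\otimes n}+\int\Theta(F)\Lambda\,\rho^{\otimes n},$$
where
$$v_i=\tilde A_i^{\top}\nabla\log\rho(x_i)+\tilde J_i+e(x_i),\qquad\Lambda=\sum_i\tilde A_i:\frac{\nabla^2\rho}\rho(x_i).$$
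Put $\Gamma=\frac1{2\sigma}\sum_i|v_i|^2+|\Lambda|$. Since $\Theta(F)\le F(2+\log_+F)$, Young's inequality gives
$$\frac d{dt}\int\Phi(F)\rho^{\otimes n}+\frac\sigma2\mathcal D\le\int F(2+\log_+F)\,\Gamma\,\rho^{\otimes n}.\tag{18}$$

Under $\rho^{\otimes n}$ and given $x_i$, the vector $v_i-e(x_i)$ is an average of $n-1$ independent centered vectors bounded by $Ca$. Hoeffding's inequality and Jensen's inequality in $i$ give $\int\exp(c\sum_i|v_i|^2/a^2)\rho^{\otimes n}\le C$.

The variable $\Lambda$ has the form in Lemma 5, with kernel
$$\psi(x,y)=\big(\tilde A(x-y)-\tilde A*\rho(x)\big):\nabla^2\rho(x)/\rho(x).$$
This kernel is bounded by $Ca$. It is centered in $y$ by construction, and in $x$ because $\operatorname{div}\operatorname{div}\tilde A=0$.

As $a$ is bounded, $z=c\Gamma/a$ satisfies $\int e^{2z}\rho^{\otimes n}\le C$ for small $c$. (If $a=0$, then $\Gamma=0$.) Distinguishing the cases $z\le\log F$ and $F<e^z$ gives
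$$F(2+\log_+F)z\le F(2+\log_+F)\log_+F+e^z(2+z)z\le C\big(\Phi(F)+e^{2z}\big).$$
So the right side of (18) is at most $Ca\,(1+\int\Phi(F)\rho^{\otimes n})$. By Grönwall's lemma, (5) and Theorem A,
$$\sup_{t<T}H\big(P_k(t)|P_1(t)^{\otimes k}\big)\le C\frac{k^2}{n^2},\qquad\int_0^T\mathcal D\,dt\le C.\tag{19}$$

### Step 2: one particle

Write $f=f_1$ and $\varphi(t)=2h(\frac{1+t}2)$. Then $\varphi\asymp h$ on $[0,\infty)$, and $\varphi''(t)=1/(1+t)$. Define
$$\mathcal E=\int\varphi(f)\rho\asymp H(P_1|\rho),\qquad\xi=\nabla\log(1+f),\qquad\mathcal I=\int|\xi|^2(1+f)\rho .$$
The marginal $P_1$ solves a Fokker–Planck equation with drift $f(x)^{-1}\int\tilde K(x-y)f_2(x,y)\rho(y)dy$. By (16),
$$\mathcal E'=-\sigma\mathcal I+\int\xi\cdot e\,f\rho+\iint\xi(x)\cdot\tilde K(x-y)\big(f_2(x,y)-f(x)\big)\rho^{\otimes2}.$$
The middle term is at most $Ca\sqrt{\mathcal I}/n$.

Put $\phi_y(x)=\tilde A(x-y)^\top\xi(x)$ and $\bar\phi(y)=\int\phi_y\,\rho$. Then $|\phi_y(x)|\le C|\xi(x)|$ and $|\bar\phi|\le C\sqrt{\mathcal I}$. After integration by parts in $y$, the double integral equals $T_1+T_2+T_3$, where
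$$\begin{aligned}
T_1&=\iint\big[\phi_y(x)\cdot\nabla\log\rho(y)+\xi(x)\cdot\tilde J(x-y)\big]\big(f_2(x,y)-f(x)\big)\rho^{\otimes2},\\
T_2&=\int\bar\phi\cdot\nabla f\,\rho,\\
T_3&=\iint\big(\phi_y(x)-\bar\phi(y)\big)\cdot\nabla_yf_2(x,y)\,\rho^{\otimes2}.
\end{aligned}$$

*The term $T_1$.* The bracket is bounded by $Ca|\xi(x)|$. Apply Pinsker's inequality to the law of $X^2$ given $X^1$, then Cauchy–Schwarz and (19):
$$|T_1|\le Ca\sqrt{\mathcal I}\,\big(H(P_2|P_1^{\otimes2})+H(P_1|\rho)\big)^{1/2}\le Ca\sqrt{\mathcal I}\,\big(n^{-1}+\sqrt{\mathcal E}\big).$$

*The term $T_2$.* Let $\zeta$ be $\log(1+f)$ minus its Lebesgue mean, so that $\xi=\nabla\zeta$. Since $\operatorname{div}\tilde A$ is divergence free,
$$\operatorname{div}\bar\phi(y)=\int(\operatorname{div}\tilde A)(x-y)\cdot(\zeta\nabla\rho)(x)\,dx=-\sum_{\alpha,\gamma}\int\tilde A_{\alpha\gamma}(x-y)\,\partial_\gamma(\zeta\,\partial_\alpha\rho)(x)\,dx.$$
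The Poincaré inequality on the torus gives $|\operatorname{div}\bar\phi|\le Ca\sqrt{\mathcal I}$. Hence, by Pinsker's inequality,
$$|T_2|=\Big|\int(f-1)\operatorname{div}(\rho\bar\phi)\Big|\le Ca\sqrt{\mathcal I\,\mathcal E}.$$

*The term $T_3$.* A term of this type forces the smallness condition in [18]. We estimate it by lifting it to all $n$ particles. By exchangeability,
$$T_3=\frac1{n-1}\int S\cdot\nabla_nF\,\rho^{\otimes n},\qquad S=\sum_{i<n}\big(\phi_{x_n}(x_i)-\bar\phi(x_n)\big).$$
Let $w=1+\log_+F$. For fixed $x_n$, apply the first inequality of Lemma 1 to each component of $S$, with $G=F(\cdot,x_n)$. Integrating in $x_n$ gives
$$\int\frac{F|S|^2}w\rho^{\otimes n}\le Cn\int|\xi|^2(f+1)\rho=Cn\mathcal I.$$
By symmetry, $\int wF^{-1}|\nabla_nF|^2\rho^{\otimes n}\le\mathcal D/n$. Cauchy–Schwarz therefore gives
$$|T_3|\le\frac Cn\sqrt{\mathcal I\,\mathcal D}.$$

Collecting these bounds,
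$$\mathcal E'\le-\sigma\mathcal I+C\sqrt{\mathcal I}\Big(a\sqrt{\mathcal E}+\frac{a+\sqrt{\mathcal D}}n\Big)\le Ca^2\mathcal E+C\,\frac{a^2+\mathcal D}{n^2}.$$
Since $\mathcal E(0)=0$, Grönwall's lemma and (19) give $H(P_1(t)|\rho_t)\le C/n^2$. With (1) and (19), this proves (i).

### Step 3: the vortex model

For the Biot–Savart kernel, $\sigma>0$ and smooth $\rho_0>0$, the mean field equation is the Navier–Stokes vorticity equation. It has a global smooth solution satisfying $\rho_t\ge\inf\rho_0$ and $\|\rho_t-1\|_{C^2}\le Ce^{-ct}$; see [3, §3.2] and [18, §1]. Since $J=0$, part (ii) follows from (i).

For $\sigma=0$ it is the Euler vorticity equation, whose solution also stays smooth and positive. Both $\tilde K$ and $e$ are divergence free, so the right side of (17) equals
$$-\int\Theta(F)\sum_i\big(\tilde K_i+e(x_i)\big)\cdot\nabla\log\rho(x_i)\,\rho^{\otimes n}.$$
The terms containing $e$ have a bounded sum. The others form a statistic as in Lemma 5, with the doubly centered kernel
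$$\psi(x,y)=\big(\tilde K(x-y)-\tilde K*\rho(x)\big)\cdot\nabla\log\rho(x).$$
Take an even mollifier. Then $\tilde K$ is odd and $|\tilde K(x)|\le C/|x|$, so the symmetrization of $\psi$ is bounded by $Ca$. Lemma 5 and the end of Step 1 give the first bound in (19), which is (iii).

It remains to identify the limit of the mollified vortex systems. Let $\mathsf g$ be the periodic Green function and $\mathcal H=\sum_{i<j}\mathsf g(x_i-x_j)$. This function is bounded below and tends to $+\infty$ at collisions. Away from collisions, its gradient is orthogonal to the drift and its Laplacian is constant. Itô's formula and optional stopping show that almost surely there is no collision in finite time. Since $\tilde K\to K$ in $C^1$ away from the origin, the mollified solutions converge almost surely to the actual solution. ∎
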